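# On the shape of a critical vacant cluster of random interlacements in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacant set of random interlacements on $\mathbb Z^d$ at its critical level $u_*$, for large $d$. Our main theorem identifies the scaling limit of the vacant component of the origin. Both as a measure and as a compact set, it converges to the total occupation measure of super-Brownian motion. As applications, we obtain exact asymptotics for the tails of its volume and of its diameter, and we show that a large critical component has the shape of the integrated super-Brownian excursion. The proof does not use the lace expansion.

## 1 Introduction

Random interlacements were introduced by Sznitman [19] to describe the trace left locally by a random walk on a large torus. They form a Poisson cloud of doubly infinite trajectories in $\mathbb Z^d$, $d\ge3$, with intensity proportional to a level $u$. The set $\mathcal V^u$ of unvisited sites is characterized by
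$$\mathbb P[K\subset\mathcal V^u]=\exp\{-u\operatorname{cap}(K)\},\qquad K\subset\mathbb Z^d\text{ finite}.\tag{1.1}$$
It percolates below a critical level $u_*\in(0,\infty)$ and not above it [18, 19].

Teixeira [21] bounded the tails of the diameter and of the volume of a finite vacant cluster, for $d\ge5$ and small $u$. He asked for their true order and for their behaviour at other levels. Much has since been learned away from $u_*$: see [8] for small $u$ in all dimensions, [9] for the sharpness of the transition, and [12] for the decay of connectivities at every $u\ne u_*$. These results do not reach the critical level, whose description is raised as an open problem in [9, §1.2]. For large $d$, Sznitman [20] showed that $u_*\sim\log d$.

Here we describe the component $\mathcal C$ of the origin in $\mathcal V^{u_*}$ when $d$ is large. Our main result, Theorem 3.1, says that
$$\Big(r^{-4}\sum_{x\in\mathcal C}\delta_{x/r},\ \ \mathcal C/r\Big),\text{ under }r^2\,\mathbb P,\text{ converges to a super-Brownian cluster,}\tag{1.2}$$
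up to two normalizing constants. In particular, Theorem 3.2 answers the questions of [21] at the critical level:
$$\mathbb P[|\mathcal C|\ge V]\sim A\,V^{-1/2},\qquad \mathbb P[\operatorname{diam}(\mathcal C)\ge r]\sim A'\,r^{-2}.\tag{1.3}$$
We expect (1.2) for all $d>6$. Our proof only gives it above a very large dimension, which we have not computed.

For Bernoulli percolation in high dimensions, mean-field behaviour is due to Hara and Slade [13], who also conjectured a super-Brownian limit and obtained partial results. The one-arm exponent is due to Kozma and Nachmias [15]. Super-Brownian limits, convergence of the range and sharp one-arm asymptotics were obtained only recently, see [5, 6]. For the free field on the metric graph, Cai and Ding [7] found the one-arm exponent for $d>6$. This theory rests on the BK inequality, which fails for $\mathcal V^u$: a vacant path makes every other set more likely to be vacant. The effect is not uniformly small, even for large $d$. A folded path costs only its capacity, so the expected number of vacant paths of a given length grows exponentially at every level.

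The proof of (1.2) has two ingredients:

- i) at level $u_*$, a long vacant path seldom comes back near its starting point;
- ii) the exploration of $\mathcal C$ is very close to a multitype branching process which forgets its type in one step.

For i), we use a BK inequality with a penalty for the interaction between witnesses (Lemma 2.1). A long vacant loop either splits into weakly interacting pieces, or touches itself so often that it contains many short loops far from each other. This turns an $\ell^2$ bound on long connections into a bound on loops with a better exponent. The bound on loops yields an approximate differential equation for the two-point function, which in turn improves the $\ell^2$ bound. A continuity argument carries both down to $u_*$.

For ii), the type of a branch records its last $m$ generations and the trajectories around them. By i), the older past matters only up to a high negative power of $m$. The mean matrix is close to rank one when $m\approx\log d$, and its distance to rank one is essentially squared when $m$ doubles. We then compare the Laplace functional of $\mathcal C$ with solutions of $\Delta U=U^2-\phi$.

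Several ideas are borrowed. Lemma 2.1 is proved by the duplication argument of [3]. The lower bound in Proposition 7.2 follows Aizenman and Newman [1], and the continuity argument is modelled on [13]. Differential inequalities replace the lace expansion in [10], and a Markovian renormalization for Bernoulli percolation is developed in [4]. Section 4 uses perturbed test functions as in [11].

The article is arranged as follows. Section 2 collects notation and basic tools. Section 3 states the main theorem and derives its applications. Section 4 proves it, assuming Theorem 4.1, which is ingredient ii). Section 5 deduces Theorem 4.1 from Theorem 5.1, which is ingredient i) and is proved in Sections 6 and 7.

A word on constants. An exponent $O(1)$ is bounded by an absolute constant, and $C_1,\dots,C_4$ are absolute integers. We choose a large integer $L$, then $B$ large in terms of $L$, then $d$ large in terms of both. No $O(1)$ depends on these three parameters. The constants $c,C$ are absolute, except in the proofs of Sections 3 and 4, where $d$ is fixed and multiplicative constants may depend on it and on the test functions.

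## 2 A short review and some tools

A *path* is a finite self-avoiding nearest-neighbour path, and its *size* is its number of sites. We write $\overline K$ for the union of $K$ and its outer boundary, and set $n_0=\lceil d^{1/10}\rceil$.

Let $D$ be the step distribution of simple random walk, $g$ its Green function, and $\rho(x)=g(x)/g(0)$ the probability of hitting $0$ from $x$. We use the following standard bounds for large $d$:
$$\rho(x+y)\ge\rho(x)\rho(y),\qquad\|\rho\|_2\le2,\qquad\rho(x)\le Cd^{-\min(|x|_1,2)},\tag{2.1}$$
$$\|D^{*j}\|_2^2=\|D^{*2j}\|_\infty\le(j/d)^j,\qquad\|D^{*j}*\rho\|_\infty\le2(j/d)^{j/2}.\tag{2.2}$$
Since $\rho$ is harmonic off $0$, the last bound also applies to $\rho(x)$ when $|x|_1\ge j$. The set
$$\mathcal N_n(K)=\{y:\rho(y-x)\ge n^{-4}\text{ for some }x\in K\}$$
has at most $4n^8|K|$ sites.

Let $\mu$ be $g(0)$ times the interlacement measure of [19], and let $W_K$ be the set of trajectories meeting $K$. Then $\mu(W_x)=1$ and $\mu(W_x\cap W_y)\le2\rho(x-y)$. We use the parameter $t=u/g(0)$, with critical value $t_*$. The trajectories form a Poisson process of intensity $t\mu$, and a site is vacant with probability $p=e^{-t}$. **We always assume $\log d\le t\le2\log d$**, so that $2dp\le2$. We will see that $t_*$ lies in this range.

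Let $\mathbb P^K$ be the law conditioned on $K$ being vacant. It is obtained by deleting the trajectories of $W_K$. The *interaction* of two finite sets is
$$I(K,K')=2t\sum_{x\in K,\,y\in K'}\rho(x-y)\ \ge\ t\mu(W_K\cap W_{K'}).$$
If $K=\overline P\cup A$, harmonicity and (2.1) give
$$\sum_{z\in K}\rho(y-z)\le C|P\cup A|/d\qquad\text{for }y\notin K.\tag{2.3}$$
Hence, if $S\cap K=\varnothing$ and $|S|,|P\cup A|\le d^{1/4}$,
$$p^{|S|}\le\mathbb P^K[S\text{ is vacant}]\le(1+d^{-1/3})\,p^{|S|}.\tag{2.4}$$

Let $G_{[a,b]}(x)$ be the $\mathbb P^{\{0\}}$-probability that a vacant path with size in $[a,b]$ joins $0$ to $x$. Put $G=G_{[1,\infty)}$, $\tau=pG$ and $\chi=\|G\|_1$. Let $\theta_n$ be the probability that a vacant path of size $n$ starts at $0$. The only deep result on interlacements that we use is [9, Theorem 1.2]: for $t>t_*$ the radius of the cluster of the origin has a stretched exponential tail. Thus
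$$\text{for }t>t_*,\text{ the volume of this cluster has finite moments of all orders.}\tag{2.5}$$

For a family $\mathcal K$ of finite sets, called *witnesses*, let $E(\mathcal K)$ be the event that one of them is vacant. The next lemma is proved in the Appendix.

**Lemma 2.1.** *For families $\mathcal K_1,\dots,\mathcal K_j$ and $s\ge0$,*
$$\mathbb P\Big[\text{there are vacant }K_i\in\mathcal K_i\text{ with }\sum_{i<i'}I(K_i,K_{i'})\le s\Big]\le e^s\prod_i\mathbb P[E(\mathcal K_i)].$$
*The same holds with $\mathbb P^K$ on both sides.*

Taking $\mathcal K_1=\{K\}$, we see that $\mathbb P^K[E(\mathcal K)]\le e\,\mathbb P[E(\mathcal K)]$ if all witnesses have interaction at most $1$ with $K$.

Enumerate $\mathcal K$. The first vacant witness is $K$ when $K$ is vacant and a certain event, decreasing in the vacant set, occurs. By the Harris inequality for Poisson processes [16], every $X\ge0$ increasing in the vacant set therefore satisfies
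$$\mathbb E^{K'}[1_{E(\mathcal K)}X]\le\mathbb P^{K'}[E(\mathcal K)]\,\sup_{K\in\mathcal K}\mathbb E^{K'\cup K}[X].\tag{2.6}$$

Given $n$ and a finite set $J\subset\mathbb Z^d$, a *move* either adds an element of $\pm J$ or follows a vacant path of size at most $n$. Let $R(x)$ be the set of sites that can be reached from $x$ in a given number $O(1)$ of moves.

**Lemma 2.2.** *Let $n\ge n_0$ and assume $\|G_{[1,n]}\|_1\le n^{O(1)}$. Then $\mathbb E^K|R(x)|^k\le(kn+|K|+|J|)^{O(k)}$. In particular, if $k=O(1)$, and $J$ and the witnesses of $\mathcal K$ have size $n^{O(1)}$, then*
$$\mathbb E\big[1_{E(\mathcal K)}|R(0)|^k\big]\le n^{O(1)}\,\mathbb P[E(\mathcal K)].$$

*Proof.* Let $\mathcal N=\mathcal N_{n+|K|}(K)$. A path of size at most $n$ from $x$ either ends in $\mathcal N$, or has a final part that avoids $\mathcal N$ and starts in $\overline{\mathcal N}\cup\{x\}$. That part has interaction at most $1$ with $K$. By Lemma 2.1, the mean number of sites reached in one move under $\mathbb P^K$ is at most $(n+|K|+|J|)^{O(1)}$. Now sum over the endpoints of the $O(k)$ moves one after another, using (2.6) each time. Each step adds at most $n$ sites to $K$. $\square$

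Finally, let $\mathbb N_x$ be the canonical measure of super-Brownian motion started at $x$, and let $\mathcal O$ be its total occupation measure, with mass $|\mathcal O|$. We use the following facts from [17, Chapters IV–VI].

- With a suitable normalization, $U_\phi(x)=\mathbb N_x[1-e^{-\mathcal O(\phi)}]$ solves $\Delta U=U^2-\phi$, and $U_\phi=\sqrt\phi$ for constant $\phi$.
- The support of $\mathcal O$ is compact and contains $x$.
- Dilating space by $\lambda$ and mass by $\lambda^4$ turns $\mathbb N_0$ into $\lambda^2\mathbb N_0$.

Call $F\subset\mathbb R^d$ a *target* if $0\notin F$ and $F$ is a closed Euclidean ball or the complement of an open one. Then $W_F(x)=\mathbb N_x[\mathcal O(F)>0]$ solves $\Delta W=W^2$ off $F$. It is at most a constant times $\operatorname{dist}(x,F)^{-2}$, and is of this order near $F$.

## 3 The main result and its applications

Finite measures on $\mathbb R^d$ carry the weak topology, and compact sets the Hausdorff topology.

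**Theorem 3.1.** *There is $d_0$ such that, for $d\ge d_0$, the component $\mathcal C$ of the origin in $\mathcal V^{u_*}$ is almost surely finite and the following holds. For suitable $A_1,A_2\in(0,\infty)$, set $\mathcal O_r=A_1r^{-4}\sum_{x\in\mathcal C}\delta_{x/r}$. For every $\eta>0$, as $r\to\infty$,*
$$A_2r^2\,\mathbb P\big[(\mathcal O_r,\mathcal C/r)\in\cdot\,,\ |\mathcal O_r|>\eta\big]\longrightarrow\mathbb N_0\big[(\mathcal O,\operatorname{supp}\mathcal O)\in\cdot\,,\ |\mathcal O|>\eta\big]\tag{3.1}$$
*weakly. Moreover, for every target $F$,*
$$\lim_{\eta\downarrow0}\ \limsup_{r\to\infty}\ r^2\,\mathbb P\big[\mathcal C/r\text{ meets }F,\ \mathcal O_r(F)\le\eta\big]=0.\tag{3.2}$$

Before proving the theorem we give two applications.

**Theorem 3.2.** ($d\ge d_0$) *The asymptotics (1.3) hold for some $A,A'\in(0,\infty)$.*

*Proof.* Since $U_\phi=\sqrt\phi$ for constants, $\mathbb N_0[|\mathcal O|>s]=(\pi s)^{-1/2}$. The volume estimate follows from (3.1) with $r=V^{1/4}$.

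By scaling, $\mathbb N_0[\operatorname{diam}\operatorname{supp}\mathcal O\ge s]$ is a finite positive multiple of $s^{-2}$. If $\operatorname{diam}\mathcal C\ge r$, then $\mathcal C/r$ meets the target $\{|x|\ge1/2\}$. By (3.2), adding the condition $|\mathcal O_r|>\eta$ changes $r^2\,\mathbb P[\operatorname{diam}\mathcal C\ge r]$ by an amount that vanishes with $\eta$ in the limit of large $r$. Apply (3.1) and let $\eta\downarrow0$. $\square$

**Theorem 3.3.** ($d\ge d_0$) *Conditionally on $|\mathcal C|\ge V$, the uniform probability measure on $|\mathcal C|^{-1/4}\,\mathcal C$ converges in law, as $V\to\infty$, to a fixed dilation of the integrated super-Brownian excursion of Aldous [2]. The supports converge jointly.*

*Proof.* Rescale $\mathcal O$ to unit mass, dividing space by $|\mathcal O|^{1/4}$. By the scaling property, the result is independent of $|\mathcal O|$ and has the law of $\mathcal O$ given $|\mathcal O|=1$. Up to a dilation, this law defines the integrated super-Brownian excursion. Apply (3.1) and the continuous mapping theorem. $\square$

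## 4 Proof of the main result

In this section and the next, $t=t_*$. For $m\ge\log d$ put $\lambda_m=(dm)^{-L^2}$. A *type of depth $m$* is a quadruple $\mathfrak a=(x,P,A,O)$ such that:

- $P\cup A$ has at most $m^{C_1}$ sites, all within graph distance $m$ of the *position* $x$;
- with $K=\overline P\cup A$, every $y\in O$ satisfies $\rho(y-z)\ge\lambda_m$ for some $z\in K$.

There are finitely many types of given depth modulo translations.

The *forest of $\mathfrak a$* is defined under $\mathbb P^{\mathfrak a}=\mathbb P^K$. A site is *open* if it is vacant and not in $K\cup O$. Generation $0$ is $A$. Generation $j+1$ consists of the open sites adjacent to generation $j$ that belong to no earlier generation. Each of them picks a parent uniformly among its neighbours in generation $j$. Let $\mathcal F_N$ be the union of generations $0,\dots,N$, and let $Z_N$ be the size of generation $N$. The forest of $\mathfrak o=(0,\varnothing,\{0\},\varnothing)$ spans $\mathcal C$, conditioned on $0$ being vacant.

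Let $w$ be a site of generation $N-m'$ with descendants in generation $N$. Let $A_w$ be the set of these descendants. Let $P_w$ consist of $w$ and its descendants of generation less than $N$, and put $K_w=\overline{P_w}$. Let $O_w$ be the set of sites $y$ which are visited by a trajectory meeting $K_w$ and satisfy $\rho(y-z)\ge\lambda_{m'}$ for some $z\in K_w$. If $|P_w\cup A_w|>m'^{\,C_1}$, we discard $w$. Otherwise $\mathfrak a_w=(w,P_w,A_w,O_w)$ is a type of depth $m'$, which we call an *offspring at time $N$*. For $\mathfrak a$ of depth $m$, set
$$\mathcal L_N^{m,m'}f(\mathfrak a)=\mathbb E^{\mathfrak a}\sum_wf(\mathfrak a_w).$$
Functions of types carry the supremum norm.

From now on $m=2^j\lceil\log d\rceil$ for some $j\ge0$, $n=m^{C_2}$ and $\mathcal L=\mathcal L_n^{m,m}$. Define
$$\pi(f)=\mathcal Lf(\mathfrak o),\qquad\psi=\mathcal L1/\pi(1),$$
so that $\psi(\mathfrak o)=1$. With sums over the offspring at time $n$, and $e_w=w-x$, define the translation-invariant functions
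$$\alpha=\mathbb E^{\mathfrak a}\sum_w\psi(\mathfrak a_w)e_w,\qquad\beta_0=\tfrac12\mathbb E^{\mathfrak a}\sum_w\psi(\mathfrak a_w)\,e_w\otimes e_w,\qquad\beta_1=\mathbb E^{\mathfrak a}\sum_w\alpha(\mathfrak a_w)\otimes e_w,$$
$$q=\tfrac12\mathbb E^{\mathfrak a}\sum_{w\ne w'}\psi(\mathfrak a_w)\psi(\mathfrak a_{w'}),\qquad\ell=\mathbb E^{\mathfrak a}|\mathcal F_n\setminus A|.$$
By lattice symmetry, $\pi(\alpha)=0$ and $\pi(\beta_0+\beta_1)=a_m\,\mathrm{Id}$ for a number $a_m$. Put $b_m=\pi(q)$ and $c_m=\pi(\ell)$. The following is proved in Section 5.

**Theorem 4.1.** *Let $\mathfrak a$ have depth $m$.*

1. *For $N\ge m$, $\mathbb E^{\mathfrak a}|\mathcal F_N|^4\le N^{O(1)}$.*
2. *Let $2n\le N\le m^L$. There is a coupling under which, with probability at least $1-\lambda_m^{1/3}$, nothing is discarded at time $n$, and the descendants of the sets $A_w$ up to generation $N$ agree with conditionally independent forests of the types $\mathfrak a_w$.*
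3. *We have $\|\psi\|\le m^{O(1)}$ and $|\pi(\psi)-1|\le m^{-L/3}$. For translation-invariant $f$, $\|\mathcal Lf-\pi(f)\psi\|\le m^{-L/3}\|f\|$.*
4. *As $m\to\infty$, the ratios $a_m/n$, $b_m/n$, $c_m/n$ converge to limits $\mathsf a,\mathsf b,\mathsf c\in(0,\infty)$.*

Given a large $r$, choose $m$ with $m^{C_4}\le r<(2m)^{C_4}$. Here $C_4$ is so large that every factor $m^{O(1)}$ in this section is at most $r^{1/100}$, and $L\ge100C_4$.

Let $h:\mathbb Z^d\to[cr^{-4},\infty]$, and write $h(S)=\sum_{y\in S}h(y)$. For $f$ with values in $[0,1]$, define
$$v(\mathfrak a)=\mathbb E^{\mathfrak a}\big[1-e^{-h(\mathcal F_\infty\setminus A)}\big],\qquad\Psi f(\mathfrak a)=\mathbb E^{\mathfrak a}\Big[1-e^{-h(\mathcal F_n\setminus A)}\prod_w(1-f(\mathfrak a_w))\Big].$$
A forest that survives for $r^5/2$ generations collects an $h$-weight of at least $cr/2$. So Theorem 4.1(2), with $N=\lceil r^5\rceil$, gives
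$$\|v-\Psi v\|\le r^{-20}.\tag{4.1}$$
The map $\Psi$ is monotone. For $f\le f'$ and $\kappa\in[0,1]$,
$$\Psi f'\le\Psi f+\mathcal L(f'-f),\qquad\Psi(\kappa f)\ge\kappa\Psi f+(1-\kappa)\Psi0.\tag{4.2}$$
The second bound holds because the product defining $\Psi(\kappa f)$ is convex in $\kappa$.

**Lemma 4.2.** *Let $f$ take values in $[0,1]$.*

*(a) If every type satisfies $v\le f$ or $\Psi f\le f-r^{-5}$, then $v\le f$.*

*(b) If $\Psi f\ge f+r^{-5}$ wherever $f>0$, then $v\ge f$.*

*Proof.* (a) Let $\kappa\le1$ be maximal with $\kappa v\le f$. Where the second alternative holds, (4.1) and (4.2) give $f\ge\kappa\Psi v+r^{-5}\ge\kappa v+r^{-5}/2$. By maximality, $\kappa=1$.

(b) Let $\kappa\le1$ be maximal with $\kappa f\le v$. Where $f>0$,
$$\Psi0\ge cr^{-4}\,\mathbb P^{\mathfrak a}[Z_1>0]\ge cr^{-4}\,\Psi f\ge r^{-10}.$$
There we get $v\ge\Psi(\kappa f)-r^{-20}\ge\kappa f+r^{-10}/2$. Again $\kappa=1$. $\square$

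For a function $U$ on $\mathbb R^d$, we write $\psi U$ for the function $\mathfrak a\mapsto\psi(\mathfrak a)U(x)$.

**Lemma 4.3.** *Let $s\in[r^{1/10},r]$. Suppose that, within distance $10n$ of $x$, the functions $U\ge0$ and $h$ are smooth, with $|\nabla^jU|\le Cs^{-2-j}$ for $j\le3$ and $|\nabla^jh|\le Cs^{-4-j}$ for $j\le1$. Put $\tilde f=\Psi^2(\psi U)$. At types with position $x$, $\tilde f=\psi U+O(m^{O(1)}s^{-3})$ and*
$$\Psi\tilde f-\tilde f=\psi\cdot\big(a_m\Delta U-b_mU^2+c_mh\big)+O(m^{O(1)}s^{-5}).\tag{4.3}$$

*Proof.* Write $\approx$ for equality up to $O(m^{O(1)}s^{-5})$, and recall that $|e_w|\le2n$. If $f=\psi U+O(m^{O(1)}s^{-3})$, expanding the product and using Theorem 4.1(1) gives
$$\Psi f\approx\mathcal Lf+\ell h-qU^2.$$
Taylor's formula, Theorem 4.1(3) and $\pi(\alpha)=0$ give
$$\mathcal L(\psi U)\approx\psi U+\alpha\cdot\nabla U+\beta_0:\nabla^2U,\qquad\mathcal L(\alpha\cdot\nabla U)\approx\beta_1:\nabla^2U.$$
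They also give $\mathcal L(\varphi H)\approx\pi(\varphi)\psi H$, if $\varphi$ is translation invariant with norm $m^{O(1)}$ and $H$ is $h$, $U^2$ or a second derivative of $U$.

Hence $f_j=\Psi^j(\psi U)$ equals $\psi U+O(m^{O(1)}s^{-3})$ for $j\le3$, and
$$f_3-f_2\approx\mathcal L^2(f_1-f_0)\approx\mathcal L^2\big(\alpha\cdot\nabla U+\beta_0:\nabla^2U+\ell h-qU^2\big).$$
The same rules turn the last expression into (4.3). $\square$

Recall that $\mathcal L1=\pi(1)\psi$, with $\pi(1)\le s^{1/10}$. So (4.2), (4.3) and Theorem 4.1(4) give, for large $r$:
$$\text{if }\mathsf a\Delta U-\mathsf bU^2+\mathsf ch\le-cs^{-4},\text{ then }f=\tilde f+s^{-9/2}\text{ has }\Psi f\le f-r^{-5};\tag{4.4}$$
$$\text{if }\mathsf a\Delta U-\mathsf bU^2+\mathsf ch\ge cs^{-4},\text{ then }f=(\tilde f-s^{-9/2})_+\text{ has }\Psi f\ge f+r^{-5}\text{ on }\{f>0\}.\tag{4.5}$$
In (4.4) we may let $s$ depend on the position, provided it changes by at most a factor $2$ over distance $10n$.

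*Proof of Theorem 3.1.* Put $A_1=\mathsf a^2/(\mathsf b\mathsf c)$ and $A_2=\mathsf b/(\mathsf ap)$.

*Step 1: the measures.* Let $\phi$ be smooth and bounded together with its derivatives, with $\inf\phi>0$. Then $U_\phi$ is bounded, and so are its derivatives by interior elliptic estimates. For $s\in[r^{1/10},r]$ and $\kappa>0$, take
$$h=A_1s^{-4}\phi(\cdot/s),\qquad U=\kappa\,(\mathsf a/\mathsf b)\,s^{-2}U_\phi(\cdot/s).$$
Then
$$\mathsf a\Delta U-\mathsf bU^2+\mathsf ch=(\mathsf a^2/\mathsf b)\,s^{-4}(1-\kappa)(\kappa U_\phi^2+\phi)(\cdot/s).$$
Take $s=r$, and apply (4.4), (4.5) and Lemma 4.2 with $\kappa$ close to $1$ on either side. Evaluating at $\mathfrak o$, we get
$$A_2r^2\,\mathbb E\big[1-e^{-\mathcal O_r(\phi)}\big]\longrightarrow U_\phi(0).\tag{4.6}$$
In particular $\mathcal C$ is almost surely finite. Taking instead $s=r^{1/4}$, $\phi=1$ and $\kappa=2$, we get, for fixed $\delta>0$ and large $r$,
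$$\sup_{\mathfrak a}\mathbb P^{\mathfrak a}\big[|\mathcal F_\infty\setminus A|\ge\delta r/2\big]\le r^{-0.48}.\tag{4.7}$$

Let $Q_r$ be the law of $\mathcal O_r$ weighted by $A_2r^2(1-e^{-|\mathcal O_r|})$, and let $Q$ be $\mathbb N_0$ weighted by $1-e^{-|\mathcal O|}$. By (4.6), applied to $1$, $\phi$ and $\phi+1$, the total mass of $Q_r$ and its Laplace functional at $\phi$ converge to those of $Q$. The condition $\inf\phi>0$ can be relaxed to $\phi\ge0$. Indeed, adding $\delta$ to $\phi$ changes the Laplace functional by at most $Q_r[1-e^{-\delta|\mathcal O|}]$, whose limit vanishes with $\delta$. Thus $Q_r\to Q$ weakly [14, Chapter 4]. This gives (3.1) for the first coordinate.

*Step 2: hitting a target.* Let $F'$ be the closed $\delta$-neighbourhood of a target $F$, with $\delta$ small. Set $h=\infty$ on $rF$ and $h=\frac12A_1\delta^2r^{-4}$ elsewhere. Off $rF'$, put
$$U=(\mathsf a/\mathsf b)\,r^{-2}\big((1+\delta)W_{F'}(\cdot/r)+\delta\big),\qquad s(x)=\min\{r,\operatorname{dist}(x,rF')\}.$$
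Interior estimates give the derivative bounds of Lemma 4.3 where $s\ge r^{1/10}$. There,
$$\mathsf a\Delta U-\mathsf bU^2+\mathsf ch\le-(\mathsf a^2/\mathsf b)\,r^{-4}\big(\delta W_{F'}(\cdot/r)^2+\delta^2/2\big)\le-cs^{-4}.$$
Let $f=\tilde f+s^{-9/2}$ where $s\ge r^{1/10}$, and $f=1$ elsewhere.

Where $s\ge2r^{1/10}$, (4.4) applies. Where $r^{1/10}\le s<2r^{1/10}$, the forest needs at least $\delta r/2$ sites to reach $rF$, so (4.7) gives $v\le2r^{-0.48}\le f$. Lemma 4.2(a) now yields
$$\limsup_rA_2r^2\,\mathbb P[\mathcal C/r\text{ meets }F]\le(1+\delta)W_{F'}(0)+\delta.$$
The set $F'$ is a dilation of $F$ about its centre, so the right side tends to $W_F(0)$ as $\delta\downarrow0$.

By Step 1, $\liminf_rA_2r^2\,\mathbb P[\mathcal O_r(F)>\eta]\ge\mathbb N_0[\mathcal O(F^\circ)>\eta]$. This also tends to $W_F(0)$ as $\eta\downarrow0$, because $\mathcal O$ does not charge a given sphere. Subtracting the two bounds proves (3.2).

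*Step 3: the sets.* By Step 2 we may assume, up to a small error in $r^2\mathbb P$, that $\mathcal C/r$ lies in a large fixed ball. Cover the part of this ball where $|x|>2\delta$ by finitely many targets that are balls of radius $\delta$. Consider the union of $\{0\}$ and of those balls with $\mathcal O_r$-mass larger than $\eta'$. By (3.2), up to an error that vanishes with $\eta'$, this union is within Hausdorff distance $2\delta$ of $\mathcal C/r$. The same holds for $\mathcal O$ and its support. For all but countably many $\eta'$, the union is an almost everywhere continuous function of the measure. So (3.1) follows from Step 1. $\square$

## 5 Forgetting the past

A *circuit* with *jumps* $y_1,\dots,y_j$, where $j\le202$, is a cyclic sequence of $j$ disjoint paths such that path $i+1$ starts at the end of path $i$ translated by $y_i$. Its size is its total number of sites. Let $\Lambda(k)$ be the supremum, over all choices of jumps, of the probability that there is a vacant circuit of size $k$ with these jumps whose first path starts at $0$. In this section we deduce Theorem 4.1 from the following result.

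**Theorem 5.1.** *For $B$ large and $d\ge d(B)$, at $t=t_*$:*

*(a) $|2dp-1|\le d^{-1/2000}$;*

*(b) $\|G_{[1,k]}\|_1\le k^2$ and $\theta_k\ge k^{-O(1)}$ for $k\ge n_0$;*

*(c) $\Lambda(k)\le(dk)^{-B/10}$ for $k\ge\log d$.*

We start with moments. If $M\ge\log d$ and $|P\cup A|,k,N\le M$, then
$$\mathbb E^{\mathfrak a}|\mathcal F_N|^k\le M^{O(k)}.\tag{5.1}$$
For $M\ge d^{1/2000}$ this follows from Lemma 2.2. For smaller $M$, note that $k$ sites of $\mathcal F_N$ span a vacant forest built by attaching at most $k$ paths one after another. Each has $M^{O(1)}$ possible starting points and lengths. By (2.4) and (a), the sum over its steps contributes at most $e$.

Theorem 4.1(1) follows. Taking $k=N=M$, we fix $C_1$ so that
$$\mathbb P^{\mathfrak o}\big[|\mathcal F_N|>N^{C_1}\big]\le N^{-N}\qquad\text{for }N\ge\log d.\tag{5.2}$$

In the next two statements, $\mathfrak a$ has depth $m$ or $2m$, $\lambda=\lambda_m$, and $2n\le N\le m^L$. Two sites are *close* if $\rho(y-z)\ge\lambda^2$. Let $\mathcal G$ be the event that the following hold in $\mathcal F_N$:

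- (G1) no site of generation at least $n/4$ is close to a site of $K$;
- (G2) two close sites, one of which has generation at least $n/2$, are in the same tree, at tree distance less than $m$;
- (G3) for $m'\in\{m,2m\}$, each site of generation at least $n/2$ spans a subtree of at most $m'^{\,C_1}$ sites within $m'$ generations.

**Lemma 5.2.** *For a suitable $C_2$, $\mathbb P^{\mathfrak a}[\mathcal G^c]\le\lambda$.*

*Proof.* Let $Y$ be the set of sites close to $K$, and $Y^+$ the set of sites close to $Y$. Then $|Y^+|\le\lambda^{-O(1)}$. A set of size $m^{O(L)}$ that avoids $Y$ has interaction at most $1$ with $K$.

Let $Y'$ be the set of $y\notin K$ with $\sum_{z\in K}\rho(y-z)\ge m^{-3}$. By (2.3), either $Y'$ is empty or $d\le m^{O(1)}$. By (2.1), $|Y'|\le m^{O(1)}$ in both cases. Choose $C_2\ge3$ so that $n\ge20m(|Y'|+1)$.

If (G1) fails, an ancestral line gives a vacant path of size at least $n/4$, avoiding $K$, with both ends in $Y$. If it has $m$ consecutive sites outside $Y$, keep a maximal such run. If not, choose $4m$ consecutive sites outside $Y'$, and keep a subpath of size at least $m$ between two visits to $Y$. In either case the path we keep has size at least $m$, ends in $Y^+$, and interaction at most $1$ with $K$.

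Suppose that (G1) holds and that $y,z$ violate (G2). Let $\sigma$ be the tree path between them, or the union of their ancestral lines if they are in different trees. If $\sigma$ meets $Y$, follow it from $y$ and from $z$ until just before $Y$. We obtain one path, or two disjoint paths joined by a jump between close sites. They avoid $Y$, have total size at least $m$, and their free ends are in $Y^+$.

In all these cases, fixing the ends and the jump gives a circuit. By Lemma 2.1 their total probability is at most $\lambda^{-O(1)}\sum_{k\ge m}\Lambda(k)$.

If $\sigma$ avoids $Y$, it is a circuit of size at least $m$ with one jump between close sites. If (G1) holds and (G3) fails, we have a translated witness of the event in (5.2). In both cases the witness avoids $Y$ and is joined to $Y^+$ by a vacant path avoiding $Y$. Apply Lemma 2.1, translate the witness to the origin, and use Lemma 2.2. The probability is at most
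$$\lambda^{-O(1)}\Big(\sum_{k\ge m}\Lambda(k)+m^{-m}\Big).$$
By Theorem 5.1(c) and $m\ge\log d$, the sum of our bounds is at most $\lambda$ if $B$, and then $d$, are large. $\square$

**Proposition 5.3.** *Theorem 4.1(2) holds for $\mathfrak a$, with offspring of depth $m$ or $2m$. For $m_1,m_2,m_3\in\{m,2m\}$,*
$$\big\|\mathcal L_N^{m_1,m_3}-\mathcal L_n^{m_1,m_2}\mathcal L_{N-n}^{m_2,m_3}\big\|\le m^{-L^2/10}.\tag{5.3}$$

*Proof.* Put $\mathcal X=K\cup\overline{\mathcal F_{N-1}}$. Let $\mathcal G'$ be the event that $\mathcal G$ occurs, $|\mathcal X|\le\lambda^{-1/4}$, and no trajectory visits two sites $y,z\in\mathcal X$ with $\rho(y-z)<\lambda$. Deleting a trajectory can only enlarge $\mathcal X$. So Markov's inequality and the Mecke formula [16] give
$$\mathbb P^{\mathfrak a}[\mathcal G\setminus\mathcal G']\le(\lambda^{1/2}+2t\lambda)\,\mathbb E^{\mathfrak a}|\mathcal X|^2\le\lambda^{0.4}.$$

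Condition on the forest up to generation $n$ and on the trajectories meeting $X=K\cup\overline{\mathcal F_{n-1}}$. The other trajectories form an independent Poisson process. For an offspring $w$, take its descendants of generations $n,\dots,N-1$ together with their neighbours, and let $X_w$ be the part of this set outside $K_w$. Let $\omega_w$ be the set of trajectories that meet $X_w$ and avoid $K_w$.

These descendants are at tree distance more than $m$ from every site not descending from $w$. So, on $\mathcal G$, the set $X_w$ avoids $O$, and $\rho<\lambda$ between $X_w$ and each of $X\setminus K_w$ and $X_{w'}$, $w'\ne w$. On $\mathcal G'$ it follows that:

- the trajectories of $\omega_w$ avoid $X$ and every other $X_{w'}$;
- the trajectories meeting $K_w$ cover exactly $O_w\cap X_w$ in $X_w$.

Sites of $K_w$ never enter the forest after generation $n$. By induction on the generation, the descendants of $A_w$ together with $\omega_w$ are therefore a possible outcome of the exploration of $\mathfrak a_w$, with the same possible choices of parents.

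Fix the values of the sets $X_w$ and compare the densities of the finite Poisson processes involved. On $\mathcal G'$, the true law of these outcomes is at most their law under independent explorations, multiplied by
$$\exp\Big\{t\sum_w\mu(W_{X_w}\setminus W_{K_w})-t\mu\big(W_{\cup_wX_w}\setminus W_X\big)\Big\}\le\exp\{2t\lambda|\mathcal X|^2\}\le\exp\{2t\lambda^{1/2}\}.$$
The two laws are thus within $\lambda^{1/3}$ in total variation, and we may couple them so that $\mathcal G'$ occurs whenever the coupling succeeds.

On $\mathcal G'$ no trajectory meets both $K_w$ and the set $K_{w'}$ of an offspring at time $N$, by (G2). So the offspring at time $N$ agree as well. In both constructions their number has second moment $m^{O(L)}$, by (5.1). The Cauchy–Schwarz inequality gives (5.3). $\square$

The next lemma starts the induction on scales.

**Lemma 5.4.** *(a) Uniformly in $1\le N\le d^{\,c}$, the following quantities tend to $1$ as $d\to\infty$:*
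$$\mathbb E^{\mathfrak o}Z_N,\qquad N^{-1}\mathbb E^{\mathfrak o}\!\!\sum_{y\in\mathcal F_N\setminus\mathcal F_{N-1}}\!\!|y|^2,\qquad N^{-1}\mathbb E^{\mathfrak o}[Z_N(Z_N-1)].$$

*(b) For $m=\lceil\log d\rceil$, the operator $\mathcal L$ on translation-invariant functions is within $d^{-1/4}$ of an operator of rank at most one.*

*Proof.* Let $M\le d^{\,c}$ bound the number of generations, the depth of the type and $|P\cup A|$. The sites of $P\cup A$ differ in at most $M^2$ coordinates. Call a forest rooted in $A$ *generic* if its edges are parallel to distinct axes, none of them among these coordinates. In a generic forest the lattice distance is at least the tree distance, where all roots are identified.

By (2.4) and Theorem 5.1(a), the expected number of non-generic vacant forests made of one or two branches of at most $M$ steps is $M^{O(1)}/d$. Now condition a generic forest $T$ with at most $2M$ edges to be vacant, and extend it by a breadth-first search for $M$ steps. The same count shows that the extension is generic with probability $1-M^{O(1)}/d$. In that case it has no edges besides its tree edges, apart from edges between roots. So the branches of $T$, if they avoid $K\cup O$, are ancestral lines.

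Part (a) follows by summing over generic paths and generic forks. A generic path of $N$ steps has $|y|^2=N$, and a fork has $N$ possible branching times.

For (b), let $\|f\|\le1$, and decompose $\mathcal Lf(\mathfrak a)$ according to the ancestral line $\gamma$ of $w$. We may assume that $\gamma$ is generic. Let $\gamma'$ consist of its last $m$ steps. Explore $m$ generations from $w$ in the vacant set with the other sites of $\gamma'$ removed. Let $\Phi$ be the value of $f$ at the resulting offspring, or $0$ if there is none.

By (2.2), $\rho$ is smaller than any fixed power of $d$ at distance $m-2$ or more. So, when the extension is generic, $\Phi$ is the contribution of $w$. Moreover, restoring the trajectories that meet $K\cup\gamma$ but not $\gamma'$ changes $\Phi$ with probability at most $M^{O(1)}/d$. Hence
$$\mathcal Lf(\mathfrak a)=\sum_\gamma p^{\,n-m}\,\mathbb E^{\gamma'}[\Phi]+O(M^{O(1)}d^{-1/3}),$$
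where $\gamma$ runs over the generic paths from $A$ that otherwise avoid $K\cup O$.

Such a path can meet $K\cup O$ only during its first $m+1$ steps. Impose the avoidance on these steps only, and then require genericity of $\gamma'$ only. This costs $M^{O(1)}/d$. Since $\mathbb E^{\gamma'}[\Phi]$ depends only on the increments of $\gamma'$, the sum is now a function of $\mathfrak a$ times a linear functional of $f$. Here genericity of $\gamma'$ just means that its axes are distinct. $\square$

We will also need the lower bound
$$\mathbb P^{\mathfrak o}[Z_N>0]\ge N^{-O(1)}\qquad\text{for }N\ge\log d.\tag{5.4}$$
For $N\le d^{\,c}$ it follows from Lemma 5.4(a) by the second moment method. For larger $N$, we may assume $N\ge n_0$ by monotonicity. A path of size $N^{C_1}+1$ from $0$ forces $Z_N>0$ or $|\mathcal F_N|>N^{C_1}$, so Theorem 5.1(b) and (5.2) apply.

*Proof of Theorem 4.1(3).* We work modulo translations, so all operators are finite matrices. Let $\delta(T)$ be the norm of $T\otimes T$ acting on antisymmetric functions of two types. It vanishes in rank one and is submultiplicative. It satisfies $\delta(T)\le\|T\|^2$ and $|\delta(T)-\delta(T')|\le\|T-T'\|(\|T\|+\|T'\|)$.

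Write $\delta_m=\delta(\mathcal L)$. Three applications of (5.3) show that the operator at scale $2m$ is within $m^{O(1)-L^2/10}$ of
$$\mathcal L_n^{2m,m}\,\mathcal L\,\mathcal L\,\mathcal L^{m,2m}_{(2^{C_2}-3)n}.$$
Therefore $\delta_{2m}\le m^{O(1)}(\delta_m^2+m^{-L^2/10})$. Starting from Lemma 5.4(b), we get $\delta_m\le m^{-L^2/20}$ at all scales.

By (5.1), (5.4) and Lemma 5.2, for $n\le N\le m^L$,
$$N^{-O(1)}\le\mathcal L_N^{m,m}1(\mathfrak o)\le\|\mathcal L_N^{m,m}\|\le N^{O(1)}.\tag{5.5}$$
In particular $\|\psi\|\le m^{O(1)}$. Apply $\mathcal L\otimes\mathcal L$ to $f(\mathfrak b)-f(\mathfrak b')$ and evaluate at $(\mathfrak a,\mathfrak o)$. This shows that $Sf=\pi(f)\psi$ satisfies $\|\mathcal L-S\|\le m^{-L^2/30}$.

By (5.3), $\mathcal L_{(j+1)n}^{m,m}=S\mathcal L_{jn}^{m,m}+E_j$ with $\|E_j\|\le m^{-L^2/40}$, where $\mathcal L_0^{m,m}$ is the identity. So
$$\mathcal L^{m,m}_{kn}-S^k=\sum_{j<k}S^{k-1-j}E_j.$$
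By induction on $k$ and (5.5), this has norm at most $m^{-L^2/50}$ for $kn\le m^L$. Take $kn=m^L$. Since $S^k1(\mathfrak o)=\pi(\psi)^{k-1}\pi(1)$, (5.5) shows that $\pi(\psi)^{k-1}$ lies between $m^{-O(L)}$ and $m^{O(L)}$. Hence $|\pi(\psi)-1|\le m^{-L/3}$. $\square$

*Proof of Theorem 4.1(4).* Let $\zeta_m=\pi(|A|)$, and let $N=kn\le(2m)^{C_3}$. We claim that
$$\begin{aligned}&\mathbb E^{\mathfrak o}Z_N=\zeta_m+O(1/m),&&\mathbb E^{\mathfrak o}|\mathcal F_N|=kc_m+O(m^{O(1)}),\\&\mathbb E^{\mathfrak o}[Z_N(Z_N-1)]=2k\zeta_m^2b_m+O(m^{O(1)}),\quad&&\mathbb E^{\mathfrak o}\!\!\sum_{y\in\mathcal F_N\setminus\mathcal F_{N-1}}\!\!|y|^2=2dk\zeta_ma_m+O(m^{O(1)}),\end{aligned}\tag{5.6}$$
with exponents independent of $C_3$. We decompose at time $n$ using Proposition 5.3, and then apply part (3). By (5.1), all resulting errors remain negligible after $k$ steps if $L$ is large compared with $C_3$, so we omit them.

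The mean of $Z_{kn}$ is $\mathcal L^k|A|=\zeta_m\psi$. The mean volume evolves by $f\mapsto\mathcal Lf+\ell$. The second factorial moment evolves by $f\mapsto\mathcal Lf+2\zeta_m^2q$. This gives the first three formulas.

For the fourth, apply $\mathcal L^k$ to $\sum_{y\in A}|y|^2$. At each step the result has the form $f_0|x|^2+f_1\cdot x+f_2$, with translation-invariant coefficients, and $\pi(f_1)=0$ by symmetry. After two steps, $f_0=\zeta_m\psi$ and $f_1=2\zeta_m\alpha$. From then on $f_2$ evolves by $f\mapsto\mathcal Lf+2\zeta_m\operatorname{tr}(\beta_0+\beta_1)$. This proves (5.6).

Fix $C_3$ large and apply (5.6) at scales $m$ and $2m$, with the same $N=(2m)^{C_3}$. The four numbers
$$\zeta_m,\qquad c_m/n,\qquad2\zeta_m^2b_m/n,\qquad2d\zeta_ma_m/n$$
change by $O(1/m)$ when $m$ doubles. By Lemma 5.4(a) they are close to $1$ at $m=\lceil\log d\rceil$. So they converge to positive limits. $\square$

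## 6 Vacant circuits

We now turn to Theorem 5.1. The level $t$ is again variable, and $m,n$ are no longer tied as above. Our working hypothesis is
$$\|G_{[1,n]}\|_1\le n^2\quad\text{and}\quad\|G_{[n,2n]}\|_2\le n^{-B}\qquad\text{for all }n\ge n_0.\tag{H}$$
At short scales no hypothesis is needed. Counting paths with (2.2), (2.4) and $2dp\le2$ gives
$$G_{[n,n]}\le2^nD^{*(n-1)}\quad(n\le d^{1/4}),\qquad\|G_{[n,2n]}\|_2,\ \Lambda(n)\le d^{-n/3}\quad(\log d\le n\le\tfrac12d^{1/4}).\tag{6.1}$$

The first lemma says that weakly interacting witnesses inside one cluster are nearly independent, although their locations are random.

**Lemma 6.1.** *Assume the hypothesis of Lemma 2.2, with $|J|\le n^{O(1)}$. Let $\mathcal K$ be a family of sets of size at most $n$, each containing $0$ and contained in $R(0)$ whenever it is vacant. Consider the event that there are $k=200$ vacant sets $K_i\in z_i+\mathcal K$, with $z_i\in R(0)$ and pairwise interactions at most $1$. Its probability is at most $n^{O(1)}\,\mathbb P[E(\mathcal K)]^{k}$.*

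*Proof.* For each $j$, follow a sequence of moves from $0$ to $z_j$. Whenever it enters a set $\mathcal N_n(K_i)$, skip ahead to its last visit to that set. Each $i$ is used at most once. The skipped portion can be replaced by a bounded number of jumps. One of them has the form $a'_{ij}-a_{ij}$ with $a_{ij},a'_{ij}\in K_i$. The others are unit vectors or belong to $\pm J\cup\mathcal N_n(0)$.

Fix the list $v$ of all offsets $a_{ij}-z_i$ and $a'_{ij}-z_i$, setting the unused ones to $0$. It determines a set of jumps of size $n^{O(1)}$, and hence a reachable set $R_v(0)$. The event $\{z_1,\dots,z_k\in R_v(0)\}$ has a witness of size $O(n)$ that avoids all the $\mathcal N_n(K_i)$. Apply Lemma 2.1, then sum over the $z_i$ and over $v$. The probability is at most
$$C\,\sup_v\mathbb E|R_v(0)|^k\cdot\Big(\mathbb E\big[1_{E(\mathcal K)}|R(0)|^{2k}\big]\Big)^k.$$
Lemma 2.2 concludes. $\square$

**Theorem 6.2.** *Under (H), $\Lambda(n)\le n^{-3B/2}$ for all $n\ge\log d$.*

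*Proof.* We use induction on $n$. By (6.1) we may assume $n>n_0$. Fix the jumps, list the sites of the circuit as $x_0=0,x_1,\dots,x_{n-1}$, and regard the times as cyclic. Put $m=\lceil n^{0.01}\rceil$ and $k=200$. Let $J$ consist of the given jumps, the unit vectors and $\{y:\rho(y)\ge n^{-8}\}$.

A *link* is a pair of times $s,s'$ at distance at least $m$ with $\rho(x_s-x_{s'})\ge n^{-4}$. Cut the cycle into *windows* of length between $5m$ and $10m$. A window is *dirty* if it contains an endpoint of a link or an end of one of the paths, and *clean* otherwise.

*Case 1: at least $n^{0.98}$ windows are dirty.*

Take a maximal collection of pairs $s,s'$ with $\rho(x_s-x_{s'})\ge n^{-8}$, such that all the times involved are at mutual distance at least $m$. Let $T$ be the set of times at distance less than $m$ from one of them. By maximality, every link has an endpoint in $T$. By maximality and (2.1), two times outside $T$ linked to the same time are at distance less than $m$. So there are at most $(2m+1)|T|$ endpoints of links, and the collection contains at least $n^{0.95}$ pairs.

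Cut the paths into at most $2n^{0.94}$ blocks of size at most $M=\lceil n^{0.06}\rceil$. The pairs form the edges of a multigraph on the blocks. Any $\frac12n^{0.95}$ of these edges contain a subgraph of minimal degree at least $\frac14n^{0.01}$. This subgraph has a cycle of length at most $202$, where loops and double edges count as cycles. Otherwise a ball of radius $101$ in it would have more than $n$ vertices.

In each block of such a cycle, keep the subpath between the two endpoints used. We obtain a circuit with jumps in $\{\rho\ge n^{-8}\}$ and size in $[m,202M]$.

Now delete the blocks that meet the neighbourhood $\mathcal N_{202M}$ of this circuit. This removes $O(M^{10})=O(n^{0.6})$ edges, so we can repeat the construction $k$ times. We get $k$ small circuits with pairwise interactions at most $1$. By Lemma 6.1 and the induction hypothesis, Case 1 has probability at most $n^{O(1)}m^{-3Bk/2}\le n^{O(1)-3B}$.

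*Case 2: fewer windows are dirty.*

The dirty windows then cover $O(n^{0.99})$ times. Call a maximal run of dirty windows a *zone*.

We will use the following operation. Let $[a,b]$ have length at least $3m$, let $[a-m,b+m]$ contain no end of a path, and suppose that no link has exactly one endpoint in $[a,b]$. Let $b'$ be the last time in $[b,b+m)$ with $x_{b'}\in\mathcal N_n(x_{[a,b]})$. Choose $b''\in(b-m,b]$ with $\rho(x_{b'}-x_{b''})\ge n^{-4}$. Define $a',a''$ symmetrically. The *ear* is the path $x_{[a'',b'']}$, and the *rest* is the circuit without $x_{[a',b']}$. The rest avoids the neighbourhood $\mathcal N_n$ of the ear, and each end of the ear is two jumps of $J$ away from the rest.

Suppose first that at least $2k$ zones are linked to another zone. Then some $k$ links form a forest on the set of zones. Complete it to a spanning tree, using as edges the clean runs between consecutive zones. At least $k$ clean runs remain unused. Cut an ear out of one window in each of $k$ such runs.

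What remains contains $0$ and is connected through the jumps and the $k$ links. It therefore witnesses that all ends of the ears lie in $R(0)$. Apply Lemma 2.1 to the rest and the $k$ ears, and sum over these ends with Lemma 2.2. By (H) and (6.1), the probability is at most
$$n^{O(1)}\,\|G_{[m,10m]}\|_\infty^k\le n^{O(1)-2B}.$$

Suppose next that fewer than $2k$ zones are linked to another zone. Remove them, together with the zones containing ends of paths. Some remaining arc has length at least $cn$. It begins and ends with a clean window, and each link with an endpoint in it stays within one zone. Use this arc as $[a-m,b+m]$ to cut out an ear.

Split the ear at a time of a clean window near its middle. No link joins the two halves. Trimming at the split as before, we obtain two paths of size at least $cn$, each avoiding the neighbourhood $\mathcal N_n$ of the other, and joined by two jumps of $J$. Lemmas 2.1 and 2.2 bound the probability by
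$$n^{O(1)}\,\|G_{[cn,n]}*G_{[cn,n]}\|_\infty\le n^{O(1)}\,\|G_{[cn,n]}\|_2^2\le n^{O(1)-2B}.$$

Altogether $\Lambda(n)\le n^{O(1)-2B}\le n^{-3B/2}$. $\square$

We now deduce a BK inequality with no polynomial loss. A *spider* at $z$ consists of two or three paths from $z$, its *legs*, which are otherwise disjoint and may reduce to $z$. Two of its sites $a,b$, at distance $\ell\ge n_0$ along the spider, form a *knot* if $\rho(a-b)\ge\ell^{-4}$ and both are within distance $2\ell$ of $z$ along the spider. The *order* of the spider is the largest such $\ell$, or $0$ if there is no knot. Put $\varepsilon=d^{-1/5}\log d$.

**Lemma 6.3.** *Assume (H). Consider vacant spiders at $z$ whose $i$-th leg ends at $x_i$ and has size in $[a_i,b_i]$. One of order $0$ exists with probability at most*
$$(1+C\varepsilon)\,p\prod_iG_{[a_i,b_i]}(x_i-z).\tag{6.2}$$
*One of order $\ell\ge n_0$ exists with probability at most*
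$$\sum_{(v_i)}\Pi_\ell\big((v_i-z)_i\big)\prod_iG_{[a_i-5\ell,\,b_i]}(x_i-v_i),\qquad\text{where }\ \|\Pi_\ell\|_1\le\ell^{O(1)-3B/2}.\tag{6.3}$$
*In particular $\sum_\ell\|\Pi_\ell\|_1\le d^{-20}$.*

*Proof.* If there is no knot, the legs with $z$ removed have total interaction at most
$$Ct\Big(n_0^2/d+\sum_{\ell\ge n_0}\ell^{-3}\Big)\le C\varepsilon.$$
Lemma 2.1 under $\mathbb P^{\{z\}}$ gives (6.2).

If the order is $\ell$, let $K$ be the part of the spider within distance $2\ell$ of $z$. The *tail* of a leg is its part after the last visit to $\mathcal N_\ell(K)$. Let $v_i$ be the first site of the $i$-th tail, or $x_i$ if this tail is empty.

By the maximality of $\ell$, a site at distance $j>4\ell$ from $z$ has $\rho<(j/2)^{-4}$ with every site of $K$. In particular it belongs to a tail. Sites of different tails form no knot either. So $K$ and the tails have total interaction at most $Ct\ell^{-2}\le1$.

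Lemma 2.1 gives (6.3), where $\Pi_\ell/e$ is the probability of the following event. There is a vacant connected set $K\ni z$ of size at most $7\ell$, with every $v_i$ in $\overline{\mathcal N_\ell(K)}$, which contains a circuit of size $\ell+1$ with a single jump, lying in $\mathcal N_\ell(0)$. Translate this circuit to the origin and apply Lemma 2.2. We get $\|\Pi_\ell\|_1\le\ell^{O(1)}\Lambda(\ell+1)$, and Theorem 6.2 concludes. $\square$

## 7 Reaching the critical level

We first give a finite-size criterion, which starts the continuity argument.

**Lemma 7.1.** *There is an absolute $B_0$ with the following property. Let $\beta\ge B_0$ and $N\ge n_0$. Suppose that $\|G_{[1,N]}\|_1\le N^2$ and that $\theta_n\le n^{-\beta}$ for $N^{0.01}\le n\le N$. Then $\|G_{[n,n]}\|_1\le n^{-3\beta/2}$ for all $n>N$.*

*Proof.* We use induction on $n$, noting that $\theta_n\le\|G_{[n,n]}\|_1$. We have $\|G_{[1,n]}\|_1\le(2d+1)\|G_{[1,n-1]}\|_1\le n^{O(1)}$, so Lemmas 2.2 and 6.1 apply. Let $m=\lceil n^{0.01}\rceil$. In a path of size $n$ we can choose greedily $200$ subpaths of size $m$, each avoiding the neighbourhoods $\mathcal N_m$ of the previous ones. Hence
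$$\|G_{[n,n]}\|_1\le n^{O(1)}\theta_n\le n^{O(1)}\theta_m^{200}\le n^{O(1)-2\beta}.\qquad\square$$

By (2.4), the lemma applies with $N=n_0$ and $\beta=B$ as soon as $2dp\le1-d^{-1/2000}$. Together with (6.1), it shows that
$$\text{if }2dp\le1-d^{-1/2000},\text{ then (H) holds and }t\ge t_*.\tag{7.1}$$
It also shows that $\chi\le5$ at the level $t_+=\log(4d)$, where $2dp=1/2$.

**Proposition 7.2.** *If $t>t_*$ and (H) holds, the right derivative of $\tau$ satisfies*
$$\|\partial_t\tau+e^t\,\tau*\tau\|_1\le C\varepsilon\,e^t\|\tau\|_1^2.\tag{7.2}$$

*Proof.* When $t$ increases by $\delta$, the cluster is hit by a Poisson number of new trajectories, with mean at most $\delta$ times its volume. By (2.5), $t\mapsto\tau$ is therefore locally Lipschitz in $\ell^1$. Moreover $-\partial_t\tau(x)$ is the expected $\mu$-measure of the set of trajectories whose addition destroys the connection from $0$ to $x$.

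Such a trajectory meets any chosen vacant path $\gamma$ from $0$ to $x$, and every site of $\gamma$ is the centre of a spider. By Lemma 6.3,
$$-\partial_t\tau\le(1+C\varepsilon)\,p\,G*G+H,\qquad\text{with }H\ge0,\ \ \|H\|_1\le d^{-20}\chi^2.$$
Since $pG*G=e^t\tau*\tau$, it remains to prove that $\|\partial_t\tau\|_1\ge(1-C\varepsilon)p\chi^2$.

Call $z$ *pivotal* for two connected sites if it lies on every vacant path between them. If the spider formed by $\gamma$ at $z$ has no knot, then $\sum_{z'\in\gamma\setminus\{z\}}\rho(z-z')\le C\varepsilon$. By Bonferroni's inequality, the trajectories through pivotal sites of this kind have measure at least $1-C\varepsilon$ times the number of such sites. The sites with a knot contribute at most $d^{-20}\chi^2$ in total. So it suffices to show that
$$\sum_{x,y}\mathbb P^{\{0\}}[0\text{ is pivotal for }x,y]\ge(1-C\varepsilon)\chi^2.\tag{7.3}$$

The terms with $x=0$ sum to $\chi$. For $x\ne0$ connected to $0$, reveal the vacant component $S$ of $x$ in $\mathbb Z^d\setminus\{0\}$, and the trajectories meeting $\overline S$. Let $O$ be the union of $S$ and of these trajectories. Take the remaining trajectories from an independent copy of $\mathbb P^{\{0\}}$. If a vacant path from $0$ to $y$ in that copy avoids $O$, then $0$ is pivotal.

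Let $\mathcal C$ denote the cluster of $0$ at level $t$. Put $T(0)=0$ and $T(b)=\chi^{-1}\mathbb E^{\{0\}}[|\mathcal C|;\,b\in\mathcal C]$ for $b\ne0$. The Mecke formula and monotonicity give, for $b\ne0$,
$$\sum_{x\ne0}\mathbb P^{\{0\}}[x\in\mathcal C,\ b\in O]\le\chi T(b)+2t\chi\sum_a\sum_{a'\sim a}T(a)\rho(a'-b)\le Ctd\,\chi\,(T*D*\rho)(b).$$
A union bound over the site $b$ at which the path meets $O$ shows that the left side of (7.3) is at least
$$\chi^2\big(1-Ctd\,(T*T*D*\rho)(0)\big).$$

Three connected sites are the ends of a spider. So Lemma 6.3 gives $T\le2(G*G-\delta_0)+G*\Pi*G$, for some $\Pi\ge0$ with $\|\Pi\|_1\le d^{-10}$. We claim that
$$\|G^{*4}*D*\rho\|_\infty\le C,\qquad\|(G*G-\delta_0)^{*2}*D*\rho\|_\infty\le Cd^{-3/2}.$$
To see this, bound each factor $G$ by $\sum_nG_{[n,n]}$.

If the largest of the four sizes is $n>n_0$, bound that factor and $\rho$ in $\ell^2$, and the others in $\ell^1$. By (H), these terms sum to at most $\sum_{n>n_0}Cn^{9-B}\le d^{-2}$.

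If all sizes are at most $n_0$, use (6.1) and (2.2). The terms containing $j$ factors $D$ contribute at most $Cj^32^j(j/d)^{j/2}$, where $j\le4n_0$. In the second norm only $j\ge3$ occurs.

The claim follows. The relative loss in (7.3) is therefore at most $Ctd^{-1/2}\le C\varepsilon$. $\square$

If (H) holds at $t$, it holds at all larger levels. So, under the hypotheses of Proposition 7.2, integration gives
$$\|\tau_{t'}\|_1^{-1}\ge(1-C\varepsilon)(e^{t'}-e^t)\qquad\text{for }t\le t'\le2\log d.\tag{7.4}$$

**Lemma 7.3.** *Fix $\eta\in(0,1/2)$ and let $d\ge d(\eta)$. Suppose that $t>t_*$, (H) holds and $\chi\ge d^{1/5}$. Then $\{\xi\in[-\pi,\pi]^d:|\widehat G(\xi)|\ge\eta\chi\}$ has normalized measure at most $\chi^{-c(\eta)d}$.*

*Proof.* Parametrize the levels between $t_+$ and $t$ by $\sigma=\log\|\tau\|_1\in[\sigma_0,\sigma_1]$. Then $\sigma_1-\sigma_0\ge\log(\chi/5)$. By (7.2), the real characteristic function $f_\sigma=\hat\tau/\|\tau\|_1$ satisfies
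$$\partial_\sigma f=f^2-f+O(\varepsilon)$$
almost everywhere. A solution starting in $[-1,0.99]$ enters $(-\eta,\eta)$ within a time $T=T(\eta)$ and stays there. So $|f_\sigma(\xi)|\ge\eta$ implies $f_{\sigma'}(\xi)\ge0.99$ for all $\sigma'\le\sigma-T$.

The function $\sqrt{1-f}$ is subadditive. Hence $f(\xi),f(\xi')\ge0.99$ implies $f(\xi+\xi')\ge\eta$. Let $i=\lfloor(\sigma_1-\sigma_0)/T\rfloor$ and $M=2^{i-1}$. By induction on $i$, if $|f_{\sigma_1}(\xi)|\ge\eta$, then $f_{\sigma_0}(j\xi)\ge0.99$ for all $j\le M$.

At $t_+$ we have $G\ge p$ on the neighbours of $0$, so $1-f_{\sigma_0}\ge(1-\widehat D)/10$. Thus $\widehat D(j\xi)\ge0.9$ for $j\le M$. It follows that at least $d/2$ coordinates of $\xi$ satisfy $M^{-1}\sum_{j\le M}\cos(j\xi_l)\ge1/2$. By Chebyshev's inequality, each coordinate does so on a set of measure at most $2/M$. The measure we want is therefore at most $(8/M)^{d/2}$. $\square$

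**Proposition 7.4.** *If $t_*<t\le t_+$ and (H) holds, then (H) holds with both right-hand sides divided by $2$.*

*Proof.* Let $G'$ and $\chi'$ refer to the level $t+1/n$. By (7.4), $\chi'\le2n$. A vacant path of size at most $2n$ stays vacant at that level with probability at least $e^{-2}$. So $G_{[1,2n]}\le e^2G'$, which proves the first bound.

For the second bound, (6.1) lets us assume $n>\frac12d^{1/4}$. A path with size in $[n,2n]$ has at least $n/2$ sites that split it into a spider whose first leg has size in $[n/2,n]$. Apply Lemma 6.3, separating the orders $\ell\le n/20$ from the larger ones. We obtain
$$\|G_{[n,2n]}\|_2\le\frac Cn\|G_{[n/2,n]}*G'\|_2+d^{-10}\|G_{[n/4,n]}\|_2+n^{O(1)-3B/2}.$$
By (H), the last two terms are at most $n^{-B}/4$ together.

Take $\eta=c2^{-B}$. We have $|\widehat{G'}|\le2\eta n$ outside a set of measure at most $n^{-4B}$. This is trivial if $\chi'\le\eta n$, and follows from Lemma 7.3 otherwise. By Plancherel's identity and (H), the first term is at most $C\eta2^Bn^{-B}+Cn^{2-2B}$. For small $c$, this is at most $n^{-B}/4$. $\square$

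*Proof of Theorem 5.1.* Let $t_0=\max(t_*,\log d)$. By (7.1), $t_0<t_+$ and (H) holds at $t_+$. Each inequality in (H) involves finitely many sites, so it defines a closed set of levels.

Suppose that (H) holds at some $t\in(t_0,t_+]$. By (2.5), all but finitely many of its inequalities hold throughout a neighbourhood of $t$. The others are strict at $t$, by Proposition 7.4. So (H) holds near $t$. It follows that (H), and by continuity its improved form, hold on $[t_0,t_+]$.

Apply (7.4) with $t\downarrow t_0$, at the level $t'$ where $2dp=\delta:=d^{-1/12}$. There $\chi\ge1+\delta$, so
$$e^{t_0}\ge\frac{2d}\delta\Big(1-\frac1{(1-C\varepsilon)(1+\delta)}\Big)\ge2d(1-C\delta).$$
Thus $t_0=t_*$. Together with (7.1), this proves (a).

Part (c) follows from (6.1) and Theorem 6.2, and the first half of (b) is part of (H). Finally, suppose that $\theta_k<k^{-100B_0}$ at $t_*$ for some $k\ge n_0$. Since $\theta_n$ decreases in $n$, the hypotheses of Lemma 7.1 hold strictly with $N=k^{100}$ and $\beta=B_0$. By continuity they hold at some $t<t_*$. There would then be no percolation at that level, a contradiction. $\square$

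This completes the proof of Theorem 3.1.

**Remark 7.5.** Several questions remain open.

- Does Theorem 3.1 hold for every $d>6$? Our estimates lose large powers of the length, so they cannot approach that threshold.
- Is $\tau(x)$ asymptotic to a multiple of $|x|^{2-d}$ at $u_*$? Our bounds on long connections have an exponent much smaller than $d$.
- What replaces (1.2) when $3\le d\le6$?

## Appendix: Proof of Lemma 2.1

By monotone convergence we may assume that the families are finite. Classify the trajectories by their trace $\alpha$ on the union of all witnesses. Let $\eta_\alpha$ indicate that no trajectory has trace $\alpha$. These variables are independent, with means $q_\alpha$.

For a tuple $\mathbf K=(K_i)$, let $S_\alpha=\{i:K_i\cap\alpha\ne\varnothing\}$, and consider
$$\mathbb E\,\max_{\mathbf K}\prod_{\alpha:\,S_\alpha\ne\varnothing}q_\alpha^{|S_\alpha|-1}\eta_\alpha.\tag{A.1}$$
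Since $|S|-1\le\binom{|S|}2$, the product for a vacant tuple is at least $\exp\{-\sum_{i<i'}I(K_i,K_{i'})\}$. So (A.1) is at least $e^{-s}$ times the probability in the lemma.

Now replace, for one $\alpha$ at a time, the factor in (A.1) by $\prod_{i\in S_\alpha}\eta_\alpha^i$, where the $\eta^i_\alpha$ are independent copies of $\eta_\alpha$. We check that this does not decrease the expectation.

Condition on the other variables, and let $w(\mathbf K)$ be the product of the other factors. Let $w_0$ be the maximum of $w$ over the tuples with $S_\alpha=\varnothing$, or $0$ if there is none. Among the other tuples, let $\mathbf K^*$ maximize $q_\alpha^{|S_\alpha|-1}w$, and let $k=|S_\alpha(\mathbf K^*)|$. Before the replacement, the conditional expectation equals
$$w_0+\big(q_\alpha^kw(\mathbf K^*)-q_\alpha w_0\big)_+.$$
Afterwards it is at least $w_0+q_\alpha^k\big(w(\mathbf K^*)-w_0\big)_+$, which is no smaller.

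Once all factors have been replaced, the expectation is $\prod_i\mathbb P[E(\mathcal K_i)]$. The proof under $\mathbb P^K$ is the same, since $\mathbb P^K$ is a Poisson law with a smaller intensity. $\square$

## References

[1] M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).

[2] D. Aldous. Tree-based models for random distribution of mass. *J. Stat. Phys.* 73 (1993).

[3] J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. *J. Appl. Probab.* 22 (1985).

[4] A. Blanc-Renaudie. Markovian renormalisation for percolation in high-dimension: semi-decidability of mean field behavior. arXiv:2609.20764.

[5] A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

[6] M. Cabezas, D. Croydon, A. Fribergh and N. Kawamoto. Range convergence and sharp one-arm asymptotics for the critical percolation cluster in high dimensions. arXiv:2607.24561.

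[7] Z. Cai and J. Ding. One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. *Probab. Theory Related Fields* (2025).

[8] A. Drewitz, B. Ráth and A. Sapozhnikov. Local percolative properties of the vacant set of random interlacements with small intensity. *Ann. Inst. H. Poincaré Probab. Statist.* 50 (2014).

[9] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo and A. Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

[10] H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

[11] L. C. Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. *Proc. Roy. Soc. Edinburgh A* 111 (1989).

[12] S. Goswami, P.-F. Rodriguez and Y. Shulzhenko. Strong local uniqueness for the vacant set of random interlacements, arXiv:2503.14497; Sharp connectivity bounds for the vacant set of random interlacements, arXiv:2504.02777.

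[13] T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions, *Comm. Math. Phys.* 128 (1990); The scaling limit of the incipient infinite cluster in high-dimensional percolation II, *J. Math. Phys.* 41 (2000).

[14] O. Kallenberg. *Random Measures, Theory and Applications.* Springer, 2017.

[15] G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. *J. Amer. Math. Soc.* 24 (2011).

[16] G. Last and M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

[17] J.-F. Le Gall. *Spatial Branching Processes, Random Snakes and Partial Differential Equations.* Birkhäuser, 1999.

[18] V. Sidoravicius and A.-S. Sznitman. Percolation for the vacant set of random interlacements. *Comm. Pure Appl. Math.* 62 (2009).

[19] A.-S. Sznitman. Vacant set of random interlacements and percolation. *Ann. of Math.* 171 (2010).

[20] A.-S. Sznitman. On the critical parameter of interlacement percolation in high dimension. *Ann. Probab.* 39 (2011).

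[21] A. Teixeira. On the size of a finite vacant cluster of random interlacements with small intensity. *Probab. Theory Related Fields* 150 (2011); arXiv:1002.4995.
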